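\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\calR}{\mathcal{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}

\title[NIP structures with o-minimal open core]{Groups, fields and functions in NIP structures with o-minimal open core}
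\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves structure theorems for all NIP expansions of ordered fields with o-minimal open core. We show that every definable function agrees, on almost every translate of any finite set, with an o-minimal function of finitely many iterated definable derivations. We also show that every infinite definable field embeds definably into the algebraic closure of the underlying field, and that the connected component $G^{00}$ of a definably amenable group is linear modulo its center.
\end{abstract}

\maketitle

\section{Introduction}

The open core of an ordered structure, due to Miller and Speissegger \cite{MS}, keeps the definable open sets and forgets the rest. Since the work of Dolich, Miller and Steinhorn \cite{DMS}, a basic problem has been to understand what can be forgotten when the open core is o-minimal. Many of the general answers are negative. Hieronymi, Nell and Walsberg \cite{HNW} showed that any theory is interpretable in one with o-minimal open core. Block Gorman, Caulfield and Hieronymi \cite{BCH} showed that NIP and the exchange property together do not exclude functions with dense graph. Their example is an ordered vector space with discontinuous linear maps. Among the more general theories of generic endomorphisms studied by Chini \cite{Chini}, NIP again occurs only in the absence of a field. Here we prove that over a field, NIP alone forces definable functions to be generically of a single known kind: they come from derivations.\newline

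\noindent Unless stated otherwise, $\calR$ is an expansion of an ordered field $(R,<,+,\cdot)$. Its \textbf{open core} $\calR^\circ$ is the structure on $R$ generated by the definable open sets of all arities. \emph{We assume that $\calR$ has NIP and that $\calR^\circ$ is o-minimal.} In particular, $R$ is real closed. Examples include dense pairs of o-minimal fields \cite{vdD,GH} and o-minimal fields with a generic derivation \cite{FK}. Definable sets are subsets of some $R^n$, and parameters are allowed. We organize our results around three questions.

\begin{question}
Do groups definable in $\calR$ have an adjoint representation?
\end{question}

\noindent For o-minimal $\calR$ they do, by Otero, Peterzil and Pillay \cite{OPP}. For particular expansions, definable groups have been related to o-minimal ones by Eleftheriou \cite{El}, by Baro and Mart\'in-Pizarro \cite{BM}, and by Pillay, Point and Rideau-Kikuchi \cite{PPR}. Those results are more precise than ours where they apply, but they rest on a description of the definable sets, which we do not have. A definable group $G$ is \textbf{definably amenable} if its definable subsets carry a translation-invariant finitely additive probability measure. Every solvable definable group is. In a monster model $\U$, we write $G^{00}$ for the smallest type-definable subgroup of bounded index.

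\begin{thmA}
Let $G$ be a definably amenable group definable in $\calR$. Then there is a map definable in $\U$ whose restriction to $G^{00}$ is a homomorphism into some $\GL_d(\U)$ with kernel the center of $G^{00}$.
\end{thmA}

\noindent We do not know whether definable amenability can be omitted.

\begin{question}
Which infinite fields are definable in $\calR$?
\end{question}

\noindent For o-minimal $\calR$ they are $R$ and $R(i)$, up to definable isomorphism \cite{OPP}. Dense pairs show that subfields must be allowed. Nothing else occurs.

\begin{thmB}
Every infinite field definable in $\calR$ is definably isomorphic to a subfield of $R(i)$.
\end{thmB}

\noindent This fails for interpretable fields, because every NIP field is interpretable, up to elementary equivalence, in a structure satisfying our assumptions \cite{HNW}.

\begin{question}
Are derivations the only generic source of definable functions with dense graph?
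\end{question}

\noindent In a dense pair, every definable unary function is o-minimal off a small set \cite{vdD}. A generic derivation, on the other hand, has dense graph \cite{FK}. Our main result says that this is the only obstruction. A \textbf{jet map} is a map $\nabla:R^n\to R^m$ each of whose coordinates has the form
\[
z\mapsto \delta_1\circ\dots\circ\delta_k(z_i),
\]
where $k\geq 0$ and $\delta_1,\dots,\delta_k$ are derivations of the field $R$ definable in $\calR$. A definable property holds for \textbf{almost all} $x\in R^n$ if it holds with probability $1$ for every translation-invariant finitely additive probability measure on the definable subsets of $R^n$. It then holds with density $1$ along every F{\o}lner net.

\begin{thmC}
Let $f:R^n\to R$ be definable in $\calR$. Then there are a jet map $\nabla:R^n\to R^m$ and a function $F:R^k\times R^m\to R$ definable in $\calR^\circ$ with the following property. For every finite $E\subseteq R^n$ and almost all $x\in R^n$, there is $c\in R^k$ such that
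\[
f(z)=F(c,\nabla z)\quad\text{for all } z\in x+E.
\]
\end{thmC}

\noindent The point is that $F$ and $\nabla$ do not depend on $E$. The parameter $c$ may depend on $x$ and $E$. Applied to $x\mapsto f(a+1/x)$, the theorem also describes a unary function near any point $a$. An exceptional set is unavoidable: a dense pair defines no nonzero derivation, but does define the characteristic function of the smaller field. For additive maps there are no exceptions, as every definable additive map $R\to R$ is a differential operator (Proposition \ref{prop:additive}).\newline

\noindent The proofs begin with the observation that, under NIP, the translates of a definable function have finite o-minimal rank. A group fixing a type therefore acts on an o-minimal extension of finite rank. We linearize this action by adapting Kolchin's logarithmic derivative \cite{Kolchin}, using the generic types of Hrushovski and Pillay \cite{HP}. The step from the resulting representation to an embedding of a field follows the idea of \cite{OPP}.

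\subsection*{Notation}
We name all elements of $R$ and all open sets definable in $\calR$. Let $\calL$ be the resulting language and $\calL^\circ\subseteq\calL$ that of $\calR^\circ$. Fix a monster model $\U\succ\calR$ and a much larger one $\U'\succ \U$. A \textbf{model} is a small elementary substructure of $\U$. Groups, fields and actions are definable in $\calR$, and we use the same letters for their $\U$-points. We write $\dcl$ for definable closure in $\calL$ and $\cl$ for definable closure in $\calL^\circ$. \emph{Independence, bases and rank refer to the pregeometry $\cl$}, unless a vector space is in question. In these contexts a tuple or matrix stands for its set of entries. A global type is \textbf{invariant} if it is fixed by $\Aut(\U)$. For such a type $p$, we write $p|B$ for its restriction or canonical extension to $B$. Our reference for NIP is \cite{Simon}.

\section{Question 1}

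In this section we construct the logarithmic derivatives used throughout the paper and prove Theorem A.

\subsection{Finite rank}

\begin{lemma}\label{lem:rank}
Let $f(x,y)$ be a definable function with values in $\U$ and let $b$ be a tuple from $\U'$. Then $\{f(b,s): s\in\U^{|y|}\}$ has finite rank over $\U$.
\end{lemma}
\begin{proof}
We may assume that $f$ is total and definable in $\calR$. Read the formula $f(x,y)<f(x',y')$ as a relation between $(x,x')$ and $(y,y')$. By NIP, for some $k$ it omits a bipartite graph with $k$ vertices on each side. Let $Z\subseteq R^{k\times k}$ be the set of all matrices $(f(x_i,y_j))_{i,j}$. Suppose that $Z$ is dense in an open box, and pick $z\in Z$ in this box. Each of the $2^{k^2}$ open orthants with vertex $z$ then meets $Z$, so comparison with $z$ realizes every such bipartite graph. This is a contradiction. Hence the closure of $Z$ has empty interior. As this closure is definable in $\calR^\circ$, the $k^2$ entries of a matrix $(f(a_i,s_j))_{i,j}$ over $\U$ are never independent.

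Now suppose that $f(b,s_1),\dots,f(b,s_k)$ are independent over $\U$. Choose $a_1,\dots,a_k$ in $\U$ such that $a_i$ realizes $\tp(b/s_1\dots s_k a_1\dots a_{i-1})$. Row $i$ of $(f(a_i,s_j))_{i,j}$ is independent over $\dcl(s_1\dots s_ka_1\dots a_{i-1})$, which contains the earlier rows. So all entries are independent, a contradiction.
\end{proof}

\subsection{Generic types}

\begin{fact}\label{fact:nip}
The following hold because $\calR$ has NIP.
\begin{enumerate}
\item A global type is invariant if and only if it contains no formula dividing over $R$ \cite[Chapter 5]{Simon}.
\item For every tuple $e$ there is an indiscernible sequence $(e_j)_{j<\omega}$ in $\tp(e/R)$ such that $\{\varphi(x,e_j):j<\omega\}$ is inconsistent whenever $\varphi(x,e)$ divides over $R$ \cite[Section 3]{CK}.
\item For every definable group $G$, the group $G^{00}$ exists and is type-definable over $R$. If all right translates of a global type of $G$ are invariant, then its right stabilizer is $G^{00}$ \cite[Section 5]{HP}, \cite[Chapter 8]{Simon}.
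\end{enumerate}
\end{fact}

\noindent The next lemma is a variant for group actions of a standard result in \cite{HP}.

\begin{lemma}\label{lem:measure}
Let $G$ act definably on $X$, and let $P$ be the set of global types of $X$ all of whose $G$-translates are invariant. Then $P$ is closed and small. Let $\mu$ be a $G(R)$-invariant finitely additive probability measure on the subsets of $X$ definable in $\calR$. Then every set of positive measure belongs to a type in $P$.
\end{lemma}
\begin{proof}
The first assertion is clear. Suppose that $Y$ belongs to no type in $P$. By Fact \ref{fact:nip}(1) and compactness, $Y\subseteq g_1Z_1\cup\dots\cup g_mZ_m$, where $g_i\in G$ and each $Z_i\subseteq X$ divides over $R$. Apply Fact \ref{fact:nip}(2) to the tuple of all parameters involved. We obtain covers $Y\subseteq\bigcup_i g_i^jZ_i^j$ for $j<\omega$, and a number $k$ such that, for each $i$, no point lies in more than $k$ of the sets $Z_i^j$. For every $l$, the existence of $l$ such covers is first-order, so they exist in $\calR$. Thus $l\mu(Y)\leq\sum_i\sum_{j<l}\mu(Z_i^j)\leq mk$ for all $l$, and $\mu(Y)=0$.
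\end{proof}

\begin{lemma}\label{lem:definable}
Let $G$ be definably amenable and let $M$ be a model.
\begin{enumerate}
\item There is an invariant type $p$ concentrating on $G^{00}$ with right stabilizer $G^{00}$. Every element of $G^{00}$ has the form $a^{-1}a'$ with $a,a'\models p|M$.
\item Let $\rho$ be a homomorphism from $G^{00}$ to an $M$-definable group. If $\rho$ commutes with $\Aut(\U/M)$, then it is the restriction of an $M$-definable map.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{lem:measure} gives a type whose right translates are all invariant. One of these translates, $p$, concentrates on $G^{00}$, and Fact \ref{fact:nip}(3) gives its stabilizer. For $g\in G^{00}$, take $a\models p|Mg$ and $a'=ag$. This proves (1).

For (2), note that $\rho(a)\in\dcl(Ma)$. So $\rho$ agrees on the realizations of $p|M$ with an $M$-definable function $J$. By (1), the graph of $\rho$ is
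\[
\{(a^{-1}a',\,J(a)^{-1}J(a')) : a,a'\models p|M\}.
\]
This set is type-definable over $M$. By compactness it is contained in the graph of an $M$-definable function.
\end{proof}

\subsection{Logarithmic derivatives}\label{sec:log}

Let $B\subseteq\U'$ be $\cl$-closed. An \textbf{$\calL^\circ$-derivation} of $B$ is a map $\partial:B\to B$ such that $\partial F(a)=\sum_i\frac{\partial F}{\partial x_i}(a)\,\partial a_i$ for all tuples $a$ from $B$ and all functions $F$ definable in $\calR^\circ$ that are $C^1$ near $a$. These derivations are auxiliary and need not be definable. We write $\Der(B/A)$ for the set of those vanishing on $A$.

\begin{fact}[{\cite[Section 2]{FK}}]
Let $A\subseteq B$ be $\cl$-closed. The kernel of an $\calL^\circ$-derivation is $\cl$-closed, and $\Der(B/A)$ is a $B$-vector space closed under commutators. If $Y$ is a basis of $B$ over $A$, then every $\calL^\circ$-derivation of $A$ extends uniquely to one of $B$ with prescribed values on $Y$.
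\end{fact}

\noindent In particular, each $y\in Y$ has a \textbf{coordinate derivation} in $\Der(B/A)$, taking the value $1$ at $y$ and $0$ on the rest of $Y$. The coordinate derivations commute. Their common kernel is $A$: for $z\notin A$ there is $D\in\Der(B/A)$ with $Dz=1$, and $D$ agrees at $z$ with a linear combination of coordinate derivations.\newline

\noindent For the rest of this subsection we fix the following data:
\begin{itemize}
\item a definable group $G$, and $\Gamma=H^{00}$ for a definable, definably amenable normal subgroup $H$ of $G$;
\item an element $b\in G(\U')$ whose type over $\U$ is invariant and has right stabilizer $S\supseteq\Gamma$;
\item a map $h:G\to\U^m$, definable in $\calR$, such that $g\mapsto h(bg)$ is injective on $\Gamma$.
\end{itemize}
Set $V:=\cl(\U\cup h(bS))$. By Lemma \ref{lem:rank}, $V$ has a finite basis $\beta$ over $\U$ consisting of coordinates of finitely many of the tuples $h(bs)$. Choose a model $M$ that contains these elements $s$ and satisfies $h(b)\in\cl(M\beta)$.

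Two kinds of automorphisms act on $V$. For $s\in S$, let $\sigma_s$ be induced by the elementary map that fixes $\U$ pointwise and sends $b$ to $bs$. Then $\sigma_s\sigma_{s'}=\sigma_{ss'}$. For $\alpha\in\Aut(\U/M)$, let $\tilde\alpha$ be induced by the elementary map that extends $\alpha$ and fixes $b$. Then $\tilde\alpha$ fixes $\beta$, and $\tilde\alpha\sigma_s\tilde\alpha^{-1}=\sigma_{\alpha(s)}$.

The group $S$ acts $\U$-linearly on $\Der(V/\U)$ by $s\cdot D:=\sigma_sD\sigma_s^{-1}$. For $\partial\in\Der(\U/M)$, let $\hat\partial$ be its extension to $V$ with $\hat\partial\beta=0$. We define
\[
\ell_\partial(s):=\sigma_s\hat\partial\sigma_s^{-1}-\hat\partial\in\Der(V/\U).
\]
This is $\U$-linear in $\partial$, and
\begin{equation}\label{eq:cocycle}
\ell_\partial(ss')=\ell_\partial(s)+s\cdot\ell_\partial(s').
\end{equation}
A small $\cl$-closed set $N$ with $M\subseteq N\subseteq\U$ \textbf{supports} $s$ if $\ell_\partial(s)=0$ for all $\partial\in\Der(\U/N)$.

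\begin{lemma}\label{lem:support}
Let $s\in S$ and let $N$ be a small $\cl$-closed set with $M\subseteq N\subseteq\U$.
\begin{enumerate}
\item The set $N$ supports $s$ if and only if $\sigma_s(\beta)\in\cl(N\beta)$. In that case $h(bs)\in\cl(N\beta)$, and $\alpha(N)$ supports $\alpha(s)$ for all $\alpha\in\Aut(\U/M)$.
\item The element $s$ has a support of finite rank over $M$.
\item If $s\in\Gamma$ and $N$ is a model supporting $s$, then $s$ lies in $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The value of $\ell_\partial(s)$ at the basis $\sigma_s(\beta)$ is $-\hat\partial\sigma_s(\beta)$. A basis of $\U$ over $N$ is also a basis of $V$ over $\cl(N\beta)$, and its coordinate derivations on $V$ have the form $\hat\partial$ with $\partial\in\Der(\U/N)$. This gives the equivalence in (1), and hence (2). The rest of (1) follows by applying $\sigma_s$ to $h(b)\in\cl(M\beta)$, and by applying $\tilde\alpha$.

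In (3) we have $h(bs)\in\dcl(Nb)$. So $h(b\,\alpha(s))=\tilde\alpha(h(bs))=h(bs)$ for every $\alpha\in\Aut(\U/N)$. By injectivity, all these $\alpha$ fix $s$.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $N_1,N_2\subseteq\U$ be small $\cl$-closed sets containing $M$.
\begin{enumerate}
\item There is $\alpha\in\Aut(\U/M)$ with $\alpha(N_1)$ independent from $N_2$ over $M$.
\item If $N_1$ and $N_2$ are independent over $M$, then
\[
\Der(\U/M)=\Der(\U/N_1)+\Der(\U/N_2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose $\alpha$ with $\tp(\alpha(N_1)/N_2)$ finitely satisfiable in $M$. If a tuple from $N_2$ lies in a set with empty interior that is $\calL^\circ$-definable over $\alpha(N_1)$, then it lies in such a set over $M$. For (2), use a basis of $\U$ over $M$ containing bases of $N_1$ and $N_2$.
\end{proof}

\noindent We now show that the derivations $\ell_\partial(g)$ with $g\in\Gamma$ form a finite-dimensional vector space over $\U$. It plays the role of the Lie algebra of $\Gamma$.

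\begin{prop}\label{prop:lie}
After enlarging $M$, there are $d\geq 0$, a homomorphism $\Ad:S\to\GL_d(\U)$, and maps $\omega_\partial:\Gamma\to\U^d$ depending linearly on $\partial\in\Der(\U/M)$, such that for $g,g'\in\Gamma$ and $s\in S$:
\begin{enumerate}
\item $\omega_\partial(g)=0$ if and only if $\ell_\partial(g)=0$;
\item $\omega_\partial(gg')=\omega_\partial(g)+\Ad(g)\omega_\partial(g')$;
\item if $\ell_\partial(s)=0$, then $\omega_\partial(sgs^{-1})=\Ad(s)\omega_\partial(g)$;
\item for every small $N\supseteq M$, each vector in $\U^d$ equals $\omega_\partial(a)$ for some $a\in\Gamma$ and $\partial\in\Der(\U/N)$;
\item $\Ad$ commutes with $\Aut(\U/M)$, and $\Ad(s)=1$ if $s$ centralizes $\Gamma$;
\item if $\Gamma$ is abelian and $\partial,\partial'$ commute, then $\partial\,\omega_{\partial'}(g)=\partial'\omega_\partial(g)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $g\in\Gamma$ set $\frg(g):=\{\ell_\partial(g):\partial\in\Der(\U/M)\}$. By Lemma \ref{lem:support}(2), this is a finite-dimensional $\U$-vector space. Conjugation by the maps $\tilde\alpha$ shows that its dimension depends only on $\tp(g/M)$. By \eqref{eq:cocycle},
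\begin{equation}\label{eq:sum}
\frg(gg')\subseteq\frg(g)+g\cdot\frg(g').
\end{equation}
By Lemma \ref{lem:indep}(2), equality holds if $g$ and $g'$ have supports that are independent over $M$.

It follows from \eqref{eq:sum} and Lemma \ref{lem:definable}(1) that $\dim\frg(g)$ is bounded on $\Gamma$. Let $d$ be its maximum, and call $a\in\Gamma$ \textbf{full} if $\dim\frg(a)=d$. Call $a$ \textbf{full over $N$} if it also has a support independent from $N$ over $M$. By Lemma \ref{lem:indep}, such an $a$ exists for every small $N\supseteq M$, and then
\begin{equation}\label{eq:full}
\frg(a)=\{\ell_\partial(a):\partial\in\Der(\U/N)\}.
\end{equation}

Let $a_1,a_2$ be full, and let $a$ be full over a common support of both. Then $\frg(aa_j)=\frg(a)+a\cdot\frg(a_j)$. The maximality of $d$ gives $a\cdot\frg(a_j)=\frg(a)$ for $j=1,2$. Thus $\frg(a_1)=\frg(a_2)$, and we denote this space by $\frg$. Next let $g\in\Gamma$ be arbitrary and let $a$ be full over a support of $g$. Then $\frg(ag)=\frg+a\cdot\frg(g)$ and $\frg(ga)=\frg(g)+g\cdot\frg$. The second equation shows that $ga$ is full, so $\frg(g)\subseteq\frg$.

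If $s\in S$ and $\ell_\partial(s)=0$, then \eqref{eq:cocycle} gives $\ell_\partial(sgs^{-1})=s\cdot\ell_\partial(g)$. Taking $g$ full over a support of $s$ and using \eqref{eq:full}, we get $s\cdot\frg\subseteq\frg$.

Fix a $\U$-linear basis $D_1,\dots,D_d$ of $\frg$. Let $\Ad(s)$ be the matrix of $s$ on $\frg$, and let $\omega_\partial(g)$ be the coordinate vector of $\ell_\partial(g)$. Then (1)--(4) hold, and they persist when $M$ is enlarged. Enlarge $M$ so that $D_j\beta\in\cl(M\beta)$ for all $j$. Checking on $\U$ and on $\beta$, we see that each $D_j$ commutes with $\tilde\alpha$ for $\alpha\in\Aut(\U/M)$, and with $\hat\partial$ for $\partial\in\Der(\U/M)$. The former gives the first half of (5). The second half follows from (3) and (4).

Suppose that $\Gamma$ is abelian. By (5), each $D_j$ also commutes with $\sigma_g$ for $g\in\Gamma$, and hence with $\ell_\partial(g)$. By (4), the $D_j$ commute with each other. If $\partial$ and $\partial'$ commute, so do $\hat\partial$ and $\hat\partial'$, and so do their conjugates by $\sigma_g$. Therefore
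\[
0=\big[\hat\partial+\ell_\partial(g),\ \hat\partial'+\ell_{\partial'}(g)\big]
=\sum_{j=1}^d\big(\partial\,\omega_{\partial'}(g)_j-\partial'\omega_\partial(g)_j\big)D_j.
\]
This proves (6).
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $H=G$, let $b$ realize the type from Lemma \ref{lem:definable}(1), and let $h$ be the inclusion map. Then $S=\Gamma=G^{00}$. By Proposition \ref{prop:lie}(5) and Lemma \ref{lem:definable}(2), $\Ad$ is the restriction of a definable map, and its kernel contains the center.

Suppose that $\Ad(g)=1$, and let $N$ be a model supporting $g$. For $a\in\Gamma$ and $\partial\in\Der(\U/N)$, we have $\omega_\partial(gag^{-1})=\omega_\partial(a)$ by Proposition \ref{prop:lie}(3). By Proposition \ref{prop:lie}(2),
\[
\omega_\partial(a^{-1}gag^{-1})=\omega_\partial(a^{-1}a)=0.
\]
Thus $a^{-1}gag^{-1}$ lies in $N$ by Lemma \ref{lem:support}(3). So $g$ has boundedly many conjugates in $G^{00}$. Its centralizer in $G^{00}$ is then type-definable of bounded index, and hence is all of $G^{00}$.
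\end{proof}

\section{Question 2}\label{sec:fields}

Let $K$ be an infinite field definable in $\calR$, let $n\geq1$, and let $f$ be a function from $K^n$ to the underlying field, definable in $\calR$. The function $f$ is needed only in Section 4. We will apply Proposition \ref{prop:lie} to the group $G$ of affine maps $z\mapsto t+uz$ of $K^n$. We write its elements as pairs $(t,u)\in K^n\times K^\times$, so that
\[
(x,v)(t,u)=(x+vt,\,vu).
\]
We identify $t\in K^n$ with $(t,1)$, and take $H=K^n$. The group $H^{00}$ is preserved by all definable automorphisms of $H$, so it is a $K$-subspace of bounded index. Hence $\Gamma=H^{00}=K^n$.\newline

\noindent Let $P$ be the set of global types of $K^n$ all of whose translates are invariant. By Fact \ref{fact:nip}(3), these types are fixed by all translations. Solvable groups are amenable, so Lemma \ref{lem:measure} shows that $P\neq\emptyset$. It also gives a global type $r$ of $K$ all of whose images under affine bijections are invariant. This type, too, is fixed by all translations. Set $W:=\{u\in K^\times: ur=r\}$.

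\begin{lemma}\label{lem:W}
Every element of $K$ is a difference of two elements of $W$.
\end{lemma}
\begin{proof}
If $a,a'\in K^\times$ have the same type over $R$, then $ar=a'r$ by invariance of $r$ and $ar$. So $a'/a\in W$. Let $u\in K$, let $a_0\models r|R$, and let $a\models r|Rua_0$. Then $a_0\neq0$, and both $a$ and $a+ua_0$ realize $r|R$. Now $u=(a+ua_0)/a_0-a/a_0$.
\end{proof}

\noindent Fix $p\in P$. Let $v\models r$ and $x\models p|\U v$, so that $b:=(x,v)$ realizes the invariant type $p\otimes r$. By invariance, the canonical extension of $p$ to a larger model is still fixed by all translations. Hence for all $y\in K^n(\dcl(\U v))$ and $u\in W$,
\begin{equation}\label{eq:same}
(x+y,\,vu)\models p\otimes r\quad\text{and}\quad (x+y,\,v-1)\models p\otimes r.
\end{equation}
In particular, the stabilizer $S$ contains $K^n$ and all $(0,u)$ with $u\in W$. Let $h(x,v):=(x,f(x))$. These data are as required in Section \ref{sec:log}. Let $M$, $d$, $\omega_\partial$ and $\Ad$ be given by Proposition \ref{prop:lie}. By parts (2) and (5) of that proposition, each $\omega_\partial:K^n\to\U^d$ is additive.

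\begin{prop}\label{prop:A}
We have $d\geq1$, and there is an $M$-definable unital ring homomorphism $A:K\to\operatorname{Mat}_d(\U)$ such that
\begin{equation}\label{eq:A}
\omega_\partial(ut)=A(u)\,\omega_\partial(t)\quad\text{for all }t\in K^n
\end{equation}
whenever $u=u_1-u_2$ with $u_1,u_2\in W$ and $\ell_\partial(0,u_1)=\ell_\partial(0,u_2)=0$.
\end{prop}
\begin{proof}
If $d=0$, then $M$ supports every element of $K^n$. Since $K$ is infinite, this contradicts Lemma \ref{lem:support}(3).

Write $u=u_1-u_2$ as in Lemma \ref{lem:W}, and set $A(u):=\Ad(0,u_1)-\Ad(0,u_2)$. Conjugation by $(0,u_j)$ sends $t$ to $u_jt$, so Proposition \ref{prop:lie}(3) gives \eqref{eq:A}. By Proposition \ref{prop:lie}(4), $A(u)$ is the only matrix for which \eqref{eq:A} holds for all $\partial$ vanishing on some small set. It follows that $A$ is well defined and is a unital ring homomorphism. It commutes with $\Aut(\U/M)$ because $\Ad$ does. Lemma \ref{lem:definable}(2), applied to $(K,+)$, shows that $A$ is $M$-definable.
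\end{proof}

\begin{proof}[Proof of Theorem B]
Take $n=1$ and $f=0$. The matrices $A(u)$ commute, so they have a common eigenvector over the algebraically closed field $\U(i)$. The corresponding eigenvalue is a definable unital ring homomorphism $K\to\U(i)$, and thus an embedding. Since $\calR\prec\U$, such an embedding is definable in $\calR$.
\end{proof}

\section{Question 3}

We prove Theorem C in three steps. We first classify definable additive maps. We then show that the representation $A$ controls the translates of $f$. Finally, we make this uniform in the type $p$.

\subsection{Additive maps}

In this subsection we work in $\calR$.

\begin{lemma}\label{lem:span}
The closure of a definable subgroup of $(R^m,+)$ is a linear subspace. Every definable family of additive maps $R\to R$ spans a finite-dimensional $R$-vector space.
\end{lemma}
\begin{proof}
The closure $B$ is a subgroup definable in $\calR^\circ$. So $\{a\in R:aB\subseteq B\}$ is a nonzero subgroup of $R$ definable in $\calR^\circ$, and equals $R$ by o-minimality. Consequently, if $D_1,\dots,D_m$ are linearly independent definable additive maps, then $x\mapsto(D_1x,\dots,D_mx)$ has dense image and realizes all sign patterns. Within a definable family, NIP bounds $m$.
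\end{proof}

\noindent A \textbf{V-topology} is a non-discrete Hausdorff field topology in which the product of two sets bounded away from $0$ is bounded away from $0$. It is definable if it has a uniformly definable neighborhood basis at $0$. We use the following case of the main theorem of Halevi, Hasson and Jahnke \cite{HHJ}, which covers all t-henselian fields.

\begin{fact}\label{fact:hhj}
In an NIP expansion of a real closed field, the order topology is the only definable V-topology on the field.
\end{fact}

\begin{lemma}\label{lem:hom}
The only definable unital ring homomorphism $\chi:R\to R(i)$ is the inclusion.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:span}, $\chi(R)$ is not discrete. So the topology of $R(i)$ pulls back to a definable V-topology on $R$, and $\chi$ is continuous by Fact \ref{fact:hhj}. Its graph is then a closed subgroup, hence a linear subspace. Thus $\chi(x)=x\chi(1)=x$.
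\end{proof}

\noindent The second half of the next proof is the classical symbol argument for differential operators; compare Kiss and Laczkovich \cite{KL}.

\begin{prop}\label{prop:additive}
Every definable additive map $D:R\to R$ is an $R$-linear combination of the identity and of compositions of definable derivations.
\end{prop}
\begin{proof}
For $u\in R$ set $[D,u](x):=D(ux)-uD(x)$. Say that $D$ has order at most $k$ if all iterated commutators $[\dots[D,u_0],\dots,u_k]$ vanish.

We first show that $D$ has finite order. The maps $x\mapsto D(ux)$ span a finite-dimensional space by Lemma \ref{lem:span}. Let $j(u)$ be the endomorphism of this space given by precomposition with $x\mapsto ux$. Then $j$ is a definable ring homomorphism, and the span $B$ of $j(R)$ is a commutative finite-dimensional $R$-algebra. Its residue fields embed into $R(i)$ over $R$. By Lemma \ref{lem:hom}, $j(u)-u$ lies in the intersection of the maximal ideals of $B$, which is a nilpotent ideal. Since $j(u)-u$ acts as $[\,\cdot\,,u]$, the map $D$ has order at most $k$ for some $k$.

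We now use induction on $k$. If $k=0$, then $D(x)=xD(1)$. Let $k\geq1$. The map $[\dots[D,u_1],\dots,u_k]$ is multiplication by an element $\Sigma(u_1,\dots,u_k)$. The function $\Sigma$, the symbol of $D$, is definable, symmetric, and a derivation in each variable. By Lemma \ref{lem:span}, the maps $\Sigma(\,\cdot\,,u_2,\dots,u_k)$ span a finite-dimensional space of definable derivations. Choose a basis $\delta_1,\dots,\delta_m$ of it and points $e_1,\dots,e_m\in R$ such that $(\delta_i e_l)_{i,l}$ is the identity matrix. Expanding in each variable gives
\[
\Sigma(u_1,\dots,u_k)=\sum_{i_1,\dots,i_k}\Sigma(e_{i_1},\dots,e_{i_k})\,\delta_{i_1}(u_1)\cdots\delta_{i_k}(u_k).
\]
By the Leibniz rule, $\frac1{k!}\sum\Sigma(e_{i_1},\dots,e_{i_k})\,\delta_{i_1}\circ\dots\circ\delta_{i_k}$ has order at most $k$ and symbol $\Sigma$. Subtracting it from $D$ leaves a definable map of order at most $k-1$.
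\end{proof}

\subsection{Recovering the translates of a function}

We return to the setting of Section \ref{sec:fields}, where $K$ is now the field $\U$ itself. For $t\in\U^n$ we write $A(t):=(A(t_1),\dots,A(t_n))$.

\begin{prop}\label{prop:integrate}
For every $t\in\U^n$, the set $\cl(M,A(t))$ supports $t$.
\end{prop}
\begin{proof}
As $\omega_\partial$ is additive, we may assume that $t=ue$, where $u\in\U$ and $e$ is a standard basis vector. For $z\in\U$ set $\theta_\partial(z):=\omega_\partial(ze)$. Call a $\cl$-closed extension of $M$ of finite rank \textbf{adapted to $z$} if it contains $z$ and $A(z)$, and supports $ze$, $(0,z_1)$ and $(0,z_2)$ for some $z_1,z_2\in W$ with $z=z_1-z_2$. Adapted sets exist, and the notion is preserved by $\Aut(\U/M)$. If $\partial$ vanishes on a set adapted to $z$, then
\begin{equation}\label{eq:adapted}
\theta_\partial(z)=0\quad\text{and}\quad\theta_\partial(zz')=A(z)\theta_\partial(z')\ \text{ for all }z'\in\U.
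\end{equation}

Let $N_0:=\cl(M,A(u))$, let $N_1$ be adapted to $u$, and let $Y$ be a basis of $N_1$ over $N_0$. By linearity there are vectors $\xi_y\in\U^d$ such that
\[
\theta_\partial(u)=\sum_{y\in Y}(\partial y)\,\xi_y\quad\text{for all }\partial\in\Der(\U/N_0).
\]
Fix $y\in Y$. It suffices to show that $\xi_y=0$.

Let $N$ be a model containing $N_1$ and $\xi_y$. By Lemma \ref{lem:indep}(1), there are $w\in\U\setminus M$ and a set $N_2$ adapted to $w$ that is independent from $N$ over $M$. In particular $w\notin N$. Extend the union of $Y$ and a basis of $N_0$ over $M$ to a basis of $N$ over $M$. Add a basis of $N_2$, and extend to a basis of $\U$ over $M$. Let $\partial$ be the coordinate derivation of $y$, and let $\partial'$ be that of any basis element outside $N$. Then $\partial$ vanishes on $N_0$ and $N_2$, while $\partial'$ vanishes on $N$. By \eqref{eq:adapted} and two applications of Proposition \ref{prop:lie}(6),
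\begin{align*}
\partial'\big(A(w)\xi_y\big)&=\partial'\theta_\partial(uw)=\partial\,\theta_{\partial'}(uw)=\partial\big(A(u)\theta_{\partial'}(w)\big)\\
&=A(u)\,\partial\,\theta_{\partial'}(w)=A(u)\,\partial'\theta_\partial(w)=0.
\end{align*}
The common kernel of these derivations $\partial'$ is $N$, so $A(w)\xi_y\in N^d$. Suppose that $\xi_y\neq0$. Since $A(z)$ is invertible for $z\neq0$, the $N$-definable additive map $z\mapsto A(z)\xi_y$ is injective. Then $w\in N$, a contradiction.
\end{proof}

\begin{cor}\label{cor:jet}
There is a jet map $\nabla$ definable in $\calR$ such that
\[
f(x+t)\in\cl\big(\dcl(Mxv),\nabla t\big)\quad\text{for all }t\in\U^n.
\]
\end{cor}
\begin{proof}
As $h$ does not depend on its second argument, we write $h(z)=(z,f(z))$. By the choice of $\beta$, there is a finite $\Lambda\subseteq M^n$ such that $\beta$ consists of coordinates of elements of $h(x+v\Lambda)$. Proposition \ref{prop:integrate} and Lemma \ref{lem:support}(1) give
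\begin{equation}\label{eq:dilated}
h(x+vt)\in\cl\big(M,A(t),h(x+v\Lambda)\big)\quad\text{for all }t\in\U^n.
\end{equation}
This holds for every realization of $p\otimes r$ in place of $(x,v)$. We remove the factor $v$ using the identity $t=vt-(v-1)t$. By \eqref{eq:same}, we may apply \eqref{eq:dilated} to $(x+vt,v-1)$ and $-t$. This yields
\[
h(x+t)\in\cl\big(M,A(t),h(x+(v-1)\Lambda+vt)\big).
\]
For $\lambda\in\Lambda$ we may also apply \eqref{eq:dilated} to $(x+(v-1)\lambda,v)$ and $t$. This yields
\[
h(x+(v-1)\lambda+vt)\in\cl\big(\dcl(Mxv),A(t)\big).
\]
Hence $f(x+t)\in\cl(\dcl(Mxv),A(t))$.

Each entry of $A$ is an $M$-definable additive map, and so belongs to a family of additive maps definable in $\calR$. By Lemma \ref{lem:span} and $\calR\prec M$, it is an $M$-linear combination of additive maps definable in $\calR$. Proposition \ref{prop:additive} now gives $\nabla$ with $A(t)\in\cl(M,\nabla t)$ for all $t$.
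\end{proof}

\subsection{Uniformity}

\begin{proof}[Proof of Theorem C]
Keep $r$ fixed and let $p$ range over $P$. Since $P$ is small, there is a model $N$ containing the model $M$ obtained for each $p$. Fix $q\in P$, and choose $a\models q|N$ and $v_0\models r|Na$ in $\U$. As $q$ is fixed by translations and $r$ is invariant,
\begin{equation}\label{eq:shift}
\tp(v_0,a+t/N)=\tp(v_0,a/N)\quad\text{for all }t\in R^n.
\end{equation}

Consider formulas $\varphi(x,v,y)$ of the form
\[
f(x+y)=F(g(x,v),\nabla y),
\]
where $F$ is definable in $\calR^\circ$, $g$ is an $N$-definable map, and $\nabla$ is a jet map. By Corollary \ref{cor:jet}, for each $p\in P$ there is such a formula with $\varphi(x,v,a)\in p\otimes r$, that is, with $\varphi(x,v_0,a)\in p$. Since $P$ is compact, finitely many formulas $\varphi_1,\dots,\varphi_l$ suffice for all $p$. Let $F_j$, $g_j$, $\nabla_j$ be their data. Set $\nabla:=(\nabla_1,\dots,\nabla_l)$. Choose $F$ definable in $\calR^\circ$ such that the functions $F(c,\cdot)$ include all functions
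\[
(y_1,\dots,y_l)\mapsto F_j(c',\,y_j-c''),\qquad j\leq l.
\]

Let $E\subseteq R^n$ be finite, and let $Y_E$ be the set of all $x$ for which some $c$ satisfies $f(z)=F(c,\nabla z)$ for all $z\in x+E$. This set is definable in $\calR$. Let $p\in P$, let $x\models p$, and choose $j$ with $\varphi_j(x,v_0,a)\in p$. By \eqref{eq:shift} and the invariance of $p$, we have $\varphi_j(x,v_0,a+t)\in p$ for all $t\in E$. Since $\nabla_j$ is additive, this says that
\[
f(z)=F_j\big(g_j(x,v_0),\,\nabla_jz-\nabla_jx\big)\quad\text{for all }z\in x+a+E.
\]
Thus $x+a\in Y_E$. As $x+a\models p$, the set $Y_E$ belongs to $p$. So the complement of $Y_E$ belongs to no type in $P$. By Lemma \ref{lem:measure}, it has measure $0$ for every translation-invariant measure.
\end{proof}

\noindent We conclude that derivations are exactly the obstruction to the generic o-minimality of definable functions.

\begin{cor}
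The following are equivalent, and they hold if $\calR$ defines no proper subfield of $R$.
\begin{enumerate}
\item $\calR$ defines no nonzero derivation of $R$.
\item Every definable additive map $R\to R$ is linear.
\item For every definable function, Theorem C holds with $\nabla$ the identity.
\end{enumerate}
\end{cor}
\begin{proof}
Proposition \ref{prop:additive} and Theorem C show that (1) implies (2) and (3). Conversely, let $\delta$ be a nonzero definable derivation. Its kernel is a proper subfield, and (2) fails because $\delta(1)=0$. By Lemma \ref{lem:span}, the graph of $\delta$ is dense in $R^2$. So there are finite sets $E$ on which $\delta$ alternates between increasing and decreasing arbitrarily often. By additivity, it does the same on every translate of $E$. For the members of a family definable in $\calR^\circ$, the number of such alternations is bounded. Hence (3) fails for $\delta$.
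\end{proof}

\end{document}
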